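\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Tail}{\mathrm{Tail}}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\G}{\mathcal G}
\newcommand{\av}[2]{\|#1\|_{\underline L^2(#2)}}

\title{Partial and everywhere regularity in nonlocal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove gradient partial regularity for nonlinear nonlocal systems of every order $2s\in(0,2)$, with any H\"older exponent below $\min\{2s,1\}$. The codimension of the singular set is at least an explicit number $\kappa>2$, which depends only on $s$ and on the ellipticity, and grows exponentially in $1/s$. In every dimension, systems of small order therefore have no singularities.
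\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the size of the singular set in nonlocal vectorial problems, and about the way it depends on the order of the operator. In an open set $\Omega\subset\R^n$, $n\ge2$, we study the system
\begin{equation}\label{sys}
-\mathcal N_Au=0,
\end{equation}
where $u\colon\R^n\to\R^N$, $0<s<1$, and
\[
\langle-\mathcal N_Au,\varphi\rangle:=\int_{\R^n}\int_{\R^n}\Big\langle A\Big(\frac{u(x)-u(y)}{|x-y|^s}\Big),\frac{\varphi(x)-\varphi(y)}{|x-y|^s}\Big\rangle\frac{\dd x\dd y}{|x-y|^n}.
\]
On the vector field we assume that, for some $\Lambda>1$ and all $w,\xi\in\R^N$,
\begin{equation}\label{ass}
\begin{cases}
\,A\in C^1(\R^N;\R^N),\qquad A(-w)=-A(w),\\
\,|\partial A(w)\xi|\le\Lambda|\xi|,\qquad\langle\partial A(w)\xi,\xi\rangle\ge\Lambda^{-1}|\xi|^2.
\end{cases}
\end{equation}
We write $L^1_{2s}$ for the space of maps $w$ such that $(1+|x|)^{-n-2s}w\in L^1(\R^n)$.

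\begin{definition}
A map $u\in W^{s,2}_{\loc}(\Omega;\R^N)\cap L^1_{2s}$ is a weak solution to \eqref{sys} if $\langle-\mathcal N_Au,\varphi\rangle=0$ for all $\varphi\in W^{s,2}(\R^n;\R^N)$ compactly supported in $\Omega$. Its regular set $\Omega_u$ consists of the points of $\Omega$ near which $Du$ exists and is H\"older continuous.
\end{definition}

The partial regularity theory of nonlocal systems is due to De Filippis, Mingione and Nowak \cite{DMN1,DMN2}. Suppose that $s>1/2$ and that $\partial A$ is uniformly continuous. The main theorem of \cite{DMN2} then states that $u\in C^{1,\alpha}_{\loc}(\Omega_u)$ for $\alpha<2s-1$, that $\Omega_u=\Omega$ if $n=2$, and that $\dimH(\Omega\setminus\Omega_u)\le n-2-\theta$ if $n\ge3$. Here $\theta\in(0,1)$ is a non-explicit number depending on $n,N,s,\Lambda$. To our knowledge this is the best result available for \eqref{sys}. We improve the range of $s$, the exponent $\alpha$ and the dimension estimate. Set $\kappa:=\max\{\kappa_1,\kappa_2\}$, where
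\begin{equation}\label{kappa}
\kappa_1:=2+\frac{2(1-s)}{\Lambda^2-1},\qquad
\kappa_2:=\begin{cases}\exp\Big(\dfrac1{8\Lambda^4s}\Big)&\text{if }s\le\dfrac1{64\Lambda^4},\\[6pt]0&\text{otherwise.}\end{cases}
\end{equation}

\begin{theorem}[Partial regularity]\label{t1}
Let $0<s<1$, let \eqref{ass} hold, and let $u$ be a weak solution to \eqref{sys}. Then
\begin{equation}\label{main}
\begin{cases}
\,u\in C^{1,\alpha}_{\loc}(\Omega_u;\R^N)&\text{for every }\alpha<\min\{2s,1\},\\
\,\dimH(\Omega\setminus\Omega_u)\le n-\kappa&\text{if }n\ge\kappa,\\
\,\Omega_u=\Omega&\text{if }n<\kappa.
\end{cases}
\end{equation}
\end{theorem}

The number $\kappa$ is larger than $2$ and depends neither on $n$ nor on $N$. Since it diverges as $s\to0$, we obtain

\begin{corollary}[Everywhere regularity]\label{cor}
In the setting of Theorem \ref{t1}, if
\[
s<\frac1{8\Lambda^4\max\{8,\log n\}},
\]
then $u\in C^{1,\alpha}_{\loc}(\Omega;\R^N)$ for every $\alpha<2s$.
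\end{corollary}

The next result identifies $\Omega_u$. It extends to all orders the characterization found in \cite{DMN2} for $s>1/2$.

\begin{theorem}[Regular set and higher differentiability]\label{t2}
In the setting of Theorem \ref{t1}, $Du\in W^{s,2}_{\loc}(\Omega;\R^{N\times n})$ and
\begin{equation}\label{qstar}
|Du|^{q/2}\in W^{s,2}_{\loc}(\Omega)\qquad\text{for }2\le q<q_*:=\frac{2\Lambda^2}{\Lambda^2-1}.
\end{equation}
Moreover,
\begin{equation}\label{char}
\Omega_u=\Big\{x\in\Omega\colon\lim_{r\to0}r^{1-s}\Big(\fint_{B_r(x)}|Du|^2\dd y\Big)^{1/2}=0\Big\}.
\end{equation}
\end{theorem}

For $s\ge1/2$, Theorem \ref{t1} gives every H\"older exponent below one. For $s<1/2$ the threshold $2s$ cannot be raised.

\begin{theorem}[Sharpness of the exponent]\label{t3}
Let $0<s<1/2$ and $N=2$. There exist a field $A$ satisfying \eqref{ass} with $\Lambda=2$ and with $\partial A$ uniformly continuous, and a weak solution $u$ in $\Omega=B_{1/2}$, such that $0\in\Omega_u$ but, for every $\alpha>2s$, $u$ is not $C^{1,\alpha}$ in any neighbourhood of $0$.
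\end{theorem}

We add a few comments.
\begin{itemize}
\item The hypotheses of \cite{DMN2} imply \eqref{ass} with the same $\Lambda$, so Theorem \ref{t1} contains the main theorem of that paper. For $s>1/2$ the exponent improves from $2s-1$ to $1$, and the gain over codimension two becomes explicit and independent of the dimensions. For $s\le1/2$ we know of no earlier partial regularity result for \eqref{sys}.
\item Corollary \ref{cor} requires no structure of $A$, and $\Lambda$ may be arbitrarily large. Everywhere regularity was known for scalar equations \cite{CCV,DKLN}, and results for systems of Uhlenbeck type are in \cite{BDNS}.
\item We do not claim that $\kappa$ is optimal, and we do not construct solutions with a non-empty singular set. The endpoint $\alpha=2s$ is also left open.
\end{itemize}

\subsection{Minima}
Local minimizers of nonlocal functionals with a convex integrand $F\big((u(x)-u(y))/|x-y|^s\big)$ of quadratic growth solve \eqref{sys} with $A=\partial F$, see \cite[Section 1.1]{DMN2}. Theorems \ref{t1} and \ref{t2} and Corollary \ref{cor} apply to them as soon as $\partial F$ satisfies \eqref{ass}.

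\subsection{Strategy}
In \cite{DMN2} the solution is compared with affine maps, which belong to $L^1_{2s}$ only if $s>1/2$. We differentiate the system instead, as Diening, Kim, Lee and Nowak \cite{DKLN} do in the scalar case. Our localization is a variant of theirs, in which the kernel is cut off rather than the solution. It shows that $Du$ solves a linear system with coefficients
\[
a(x,y)=\partial A\Big(\frac{u(x)-u(y)}{|x-y|^s}\Big).
\]
Around a point of the set in \eqref{char}, $a$ is close in measure to the constant matrix $\partial A(0)$. The tangent system is thus the fractional Laplacian. A blow-up argument in the manner of Giusti and Miranda \cite{GM}, applied to the nonlocal excess \cite{KMS1,DMN1} of $Du$, gives the first line of \eqref{main}.

The codimension $\kappa_1$ comes from testing with $|Du|^{q-2}Du$. The algebra behind this is that of $L^p$-dissipativity and $p$-ellipticity \cite{CM,CD}. It replaces the fractional Gehring lemma of \cite{KMS} used in \cite{DMN2}.

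The main new point is the codimension $\kappa_2$. Let $V$ be a cut-off of $Du$ and let $P_t$ be the heat semigroup. We test the linear system with $WV$, where the weight is built from the solution itself:
\[
W=P_t\big[(P_t|V|^2)^{p-1}\big].
\]
By Bochner's subordination formula, the kernel $|z|^{-n-2s}$ is a superposition of Gaussians of times $\sigma t$ with respect to the measure $s\sigma^{-1-s}\dd\sigma$. This leads to an inequality for $M(t)=\|P_t|V|^2\|_{L^p}$ whose leading constants do not involve $n$ (Lemma \ref{heat}). If $M$ blows up like $t^{-1/4}$, the scales $\sigma>1$ yield a gain of order one, while the errors are of order $\Lambda^4s\log p$. Such a blow-up rate therefore cannot be exceeded as long as $p\le\kappa_2$, and a covering argument turns this into codimension $p$.

\subsection{Comparisons with the local case}
For $-\operatorname{div}A(Du)=0$ the classical bound on the singular set is $n-2-\theta$, see \cite{Giu}, and singular minimizers exist already for $n=3$ \cite{MS}. A bound of the same form was recently obtained for mixed local-nonlocal systems in \cite{AB}. Singularities can be excluded when the ellipticity ratio is close to one. This is the subject of Koshelev's theory \cite{Ko}, which is based on weighted test functions; see also \cite{BE} for explicit and dimension-free $L^p$ estimates. The bound $\kappa_1$ is a result of this kind. The bound $\kappa_2$ has no local counterpart, since the small parameter is the order of the operator.

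\subsection{Organization of the paper}
Section \ref{s2} contains two linear lemmas. The system is differentiated in Section \ref{s3}, and Section \ref{s4} gives the regularity criterion. The heat semigroup argument occupies Section \ref{s5}. The theorems are proved in Section \ref{s6}.

\section{Preliminary material}\label{s2}

\subsection{Notation}
We write $B_r=B_r(0)$, $(w)_B=\fint_Bw\dd x$ and $\av wB^2=\fint_B|w|^2\dd x$. The Gagliardo seminorm is $[w]_{s,2;B}$, and
\[
\Tail(w;B_r(x)):=r^{2s}\int_{\R^n\setminus B_r(x)}\frac{|w(y)|}{|y-x|^{n+2s}}\dd y.
\]
The fractional Sobolev, Poincar\'e and Rellich theorems are used freely, see \cite{DPV}. We set $\delta w(x,y):=w(x)-w(y)$ and $\tau_hw(x):=w(x+h)-w(x)$. We fix a radial $\chi\in C_0^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$, and define
\[
\dd\mu:=\frac{\dd x\dd y}{|x-y|^{n+2s}},\qquad\dd\mu_\chi:=\chi(x-y)\dd\mu.
\]
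A measurable field $a\colon\R^{2n}\to\R^{k\times k}$ is called \emph{admissible} if
\begin{equation}\label{adm}
a(x,y)=a(y,x),\qquad|a(x,y)\xi|\le\Lambda|\xi|,\qquad\langle a(x,y)\xi,\xi\rangle\ge\Lambda^{-1}|\xi|^2.
\end{equation}
Constants $c$ may depend on $n,N,k,s,\Lambda$ and on the exponents involved. In statements about a given solution $u$ of \eqref{sys} they may also depend on $u$.

If $u$ solves \eqref{sys} in $\Omega$, then $r^{-s}u(x_0+r\,\cdot)$ solves it in $(\Omega-x_0)/r$. All the properties of $u$ considered below are local and invariant under this change. To prove one of them near a point $x_0$ we may therefore assume that
\begin{equation}\label{norm}
x_0=0,\qquad B_6\Subset\Omega.
\end{equation}
In particular, each step of a bootstrap starts from a property known on all compact subsets of $\Omega$, and ends with another such property.

\subsection{A Caccioppoli inequality in $L^q$}
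Let $a$ be admissible, $v\in W^{s,2}(B_4;\R^k)$ and $f\in L^2(B_3;\R^k)$. We consider the system
\begin{equation}\label{lin}
\iint\langle a\,\delta v,\delta\varphi\rangle\dd\mu_\chi=\int\langle f,\varphi\rangle\dd x
\end{equation}
for all $\varphi\in W^{s,2}(\R^n;\R^k)$ compactly supported in $B_3$. Only the values of $v$ in $B_4$ enter \eqref{lin}.

\begin{lemma}\label{cacc}
If \eqref{lin} holds and $2\le q<q_*$, then
\[
\big[|v|^{q/2-1}v\big]^2_{s,2;B_1}\le c\int_{B_4}|v|^q\dd x+c\int_{B_3}|f|^q\dd x.
\]
\end{lemma}

\begin{proof}
Assume that the right-hand side is finite. For $L>0$ and $\zeta\in\R^k$ put $j(\zeta):=\min\{|\zeta|,L\}^{q-2}$, $J(\zeta):=j(\zeta)\zeta$ and $\Psi(\zeta):=j(\zeta)^{1/2}\zeta$. The maps $J$ and $\Psi$ are Lipschitz. Off the sphere $|\zeta|=L$, the matrix $\partial J$ is symmetric with eigenvalues in $[j,(q-1)j]$, and $|\partial\Psi|\le\frac q2j^{1/2}$. Let
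\[
m(x,y):=\int_0^1j\big(v(y)+t\,\delta v\big)\dd t.
\]
Integration along the segment gives
\[
\Big|\delta J(v)-\frac q2\,m\,\delta v\Big|\le\Big(\frac q2-1\Big)m|\delta v|,\qquad|\delta\Psi(v)|^2\le\frac{q^2}4m|\delta v|^2.
\]
Hence
\[
\langle a\,\delta v,\delta J(v)\rangle\ge\Big[\frac q{2\Lambda}-\Lambda\Big(\frac q2-1\Big)\Big]m|\delta v|^2,
\]
and the bracket is positive exactly when $q<q_*$. On a quarter of the segment the modulus is at least $\frac12\max\{|v(x)|,|v(y)|\}$. Thus $j(v(y))\le2^qm$, and so $|J(v(y))|\le c\,m^{1/2}|v(y)|^{q/2}$.

Let $\eta$ be a cut-off function with values in $[0,1]$, and let $\varphi:=\eta^2J(v)$. If $\eta(x)\ge\eta(y)$ we write $\delta\varphi=\eta(x)^2\delta J(v)+\delta(\eta^2)J(v(y))$, and note that $|\delta(\eta^2)|\le2\eta(x)|\delta\eta|$. The other case is symmetric. Young's inequality gives
\begin{equation}\label{point}
\langle a\,\delta v,\delta\varphi\rangle\ge\frac1c\max\{\eta(x),\eta(y)\}^2|\delta\Psi(v)|^2-c|\delta\eta|^2\big(|v(x)|^q+|v(y)|^q\big).
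\end{equation}
Take $\eta\in C_0^\infty(B_2)$ with $\eta=1$ on $B_1$, and use $\varphi$ in \eqref{lin}, where $|\langle f,\varphi\rangle|\le|f|^q+|v|^q$. This bounds the part of $[\Psi(v)]^2_{s,2;B_1}$ where $|x-y|\le1/2$. The remaining part is at most $c\int_{B_1}|v|^q\dd x$. We conclude by letting $L\to\infty$ and using Fatou's lemma.
\end{proof}

\subsection{The fractional Laplacian}
We use two classical facts, see \cite{FR,Si}. First, if $w\in L^1_{2s}$ is $s$-harmonic in a ball in the sense of distributions, then it is smooth there, and its $C^1$ norm on a smaller ball is controlled by its $L^1_{2s}$ norm. Second, on functions supported in a fixed ball, the Riesz potential $I_{2s}$ is bounded from $L^p$ to $L^{\tilde p}_{\loc}$ if $0\le1/p-1/\tilde p<2s/n$, and from $L^\infty$ to $C^{0,\beta}_{\loc}$ if $\beta<\min\{2s,1\}$.

\begin{lemma}\label{flap}
Suppose that $\|w\|_{L^2(\R^n)}\le c_0$ and that $(-\Delta)^sw=F$ in $B_{1/4}$, with $|F|\le c_0(1+|w|)$. Then $\|w\|_{C^{0,\beta}(B_{1/8})}\le c(c_0,\beta)$ for every $\beta<\min\{2s,1\}$.
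\end{lemma}

\begin{proof}
For $r\le1/4$ the map $w-I_{2s}(\one_{B_r}F)$ is $s$-harmonic in $B_r$ and bounded in $L^1_{2s}$. A bound for $w$ in $L^p(B_r)$ thus gives one in $L^{\tilde p}$ on any smaller ball, if $1/p-1/\tilde p<2s/n$. After finitely many steps $w$, and hence $F$, is bounded in $B_{1/6}$. One more step gives the claim.
\end{proof}

\section{Higher differentiability}\label{s3}

In this section and in the next one, $0<s<1$ and $u$ is a weak solution to \eqref{sys}. We put $U(x,y):=\delta u(x,y)/|x-y|^s$.

\begin{lemma}[Localization]\label{local}
Under \eqref{norm} there is $T\in C^1(B_4\times\R^N;\R^N)$ with
\begin{equation}\label{Tb}
|T(x,\zeta)|+|D_xT(x,\zeta)|\le c(1+|\zeta|),\qquad|\partial_\zeta T(x,\zeta)|\le c,
\end{equation}
such that, for every $\varphi\in W^{s,2}(\R^n;\R^N)$ compactly supported in $B_4$,
\begin{equation}\label{trunc}
\iint|x-y|^s\langle A(U),\delta\varphi\rangle\dd\mu_\chi=\int\langle T(x,u(x)),\varphi\rangle\dd x.
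\end{equation}
\end{lemma}

\begin{proof}
Define
\[
T(x,\zeta):=-2\int_{\R^n}(1-\chi(x-y))\,A\Big(\frac{\zeta-u(y)}{|x-y|^s}\Big)\frac{\dd y}{|x-y|^{n+s}}.
\]
The integrand vanishes unless $|x-y|\ge1/2$, and then $1+|y|\le c|x-y|$. By \eqref{ass}, the integrand and its $x$-derivatives are bounded by $c(|\zeta|+|u(y)|)(1+|y|)^{-n-2s}$, and its $\zeta$-derivatives by $c(1+|y|)^{-n-2s}$. Since $u\in L^1_{2s}$, this proves \eqref{Tb}. To obtain \eqref{trunc}, split $1=\chi+(1-\chi)$ in the weak formulation. In the second part, which converges absolutely, use Fubini's theorem and the oddness of $A$.
\end{proof}

The iteration of difference quotients in the next proof follows \cite{BL,DKLN,DMN2}. We let $N\times N$ matrices act on $\R^{N\times n}$ column by column, which preserves \eqref{adm}.

\begin{proposition}\label{diff}
We have $Du\in W^{s,2}_{\loc}(\Omega;\R^{N\times n})$, and \eqref{qstar} holds. Under \eqref{norm}, the map $v:=\one_{B_4}Du$ solves \eqref{lin} with
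\begin{equation}\label{af}
a=\partial A(U),\qquad|f|\le c(1+|u|+|v|).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Differences.} Assume \eqref{norm}. Let $|h|<1$ and let $\varphi$ be supported in $B_3$. Test \eqref{trunc} with $\tau_{-h}\varphi$. As $\mu_\chi$ is invariant under $(x,y)\mapsto(x+h,y+h)$, we find that $\tau_hu$ solves \eqref{lin} with data
\[
a_h:=\int_0^1\partial A\big((1-t)U(x,y)+tU(x+h,y+h)\big)\dd t,\qquad f_h:=\tau_h[T(\cdot,u)].
\]
The field $a_h$ is admissible because $\partial A$ is even. By \eqref{Tb}, $|f_h|\le c|\tau_hu|+c|h|(1+|u|)$. Lemma \ref{cacc} with $q=2$ yields
\begin{equation}\label{dq}
\|\tau_hu\|_{W^{s,2}(B_1)}\le c\|\tau_hu\|_{L^2(B_4)}+c|h|.
\end{equation}

\emph{Step 2: Iteration.} Say that $(D_\beta)$ holds if $\|\tau_hu\|_{L^2(K)}=O(|h|^\beta)$ as $h\to0$, for every compact $K\subset\Omega$. Clearly $(D_0)$ holds. Fix $s'\in(0,s)$ with $1/s'\notin\mathbb N$, and assume $(D_\beta)$ for some $\beta<1$ which is an integer multiple of $s'$. We apply the standard inequality $\|\tau_hw\|_{L^2(B_{1/2})}\le c|h|^{s'}\|w\|_{W^{s,2}(B_1)}$ to $w=\tau_hu$. By \eqref{dq}, $\|\tau_h^2u\|_{L^2(B_{1/2})}\le c|h|^{\beta+s'}$ for small $h$. Since $2\tau_hu=\tau_{2h}u-\tau_h^2u$, the function $\omega(h):=|h|^{-1}\|\tau_hu\|_{L^2(B_{1/2})}$ satisfies
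\[
\omega(h)\le\omega(2h)+c|h|^{\beta+s'-1}.
\]
As $\beta+s'\ne1$, a dyadic summation gives $\omega(h)\le c(1+|h|^{\beta+s'-1})$. This proves $(D_{\min\{\beta+s',1\}})$. After finitely many steps we reach $(D_1)$, that is, $u\in W^{1,2}_{\loc}(\Omega)$. Dividing \eqref{dq} by $|h|$ then shows that $Du\in W^{s,2}_{\loc}(\Omega)$.

\emph{Step 3: The system for $Du$.} Take $h=te_i$ and let $t\to0$. Then $t^{-1}\tau_hu\to D_iu$ in $W^{s,2}(B_4)$ and, by the chain rule, $t^{-1}f_h\to D_i[T(\cdot,u)]$ in $L^2(B_3)$. Along a sequence, $a_h\to\partial A(U)$ boundedly and almost everywhere. We can thus pass to the limit in Step 1, and \eqref{Tb} gives \eqref{af}.

\emph{Step 4: Proof of \eqref{qstar}.} Let $2\le q<q_*$ and suppose that $Du\in L^q_{\loc}(\Omega)$. Then $u\in L^q_{\loc}(\Omega)$ as well, so $f\in L^q(B_3)$. Lemma \ref{cacc} gives $|Du|^{q/2}\in W^{s,2}_{\loc}(\Omega)$, and the Sobolev embedding gives $Du\in L^{qn/(n-2s)}_{\loc}(\Omega)$. Starting from $q=2$, any $q<q_*$ is reached in finitely many steps.
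\end{proof}

\section{Linearization and excess decay}\label{s4}

For a ball $B$ we use the excess
\[
E(w;B):=\av{w-(w)_B}B+\Tail(w-(w)_B;B).
\]
The following lemma is a variant of the decay estimates in \cite{DMN1}, in which ellipticity is required only inside the ball.

\begin{lemma}\label{decay}
Let $0<\beta<\min\{2s,1\}$. There exist $\theta\in(0,1/8)$, $\eps_0>0$ and $c_*$ with the following property. Let $b$ satisfy the first two conditions in \eqref{adm} on $\R^{2n}$, and the third one on $B_1\times B_1$. Let $\bar b$ be a constant admissible matrix with
\[
\fint_{B_1}\fint_{B_1}|b-\bar b|\dd x\dd y\le\eps_0.
\]
Let $w\in W^{s,2}(B_1;\R^k)\cap L^1_{2s}$ and $g\in L^2(B_1;\R^k)$ satisfy $\iint\langle b\,\delta w,\delta\varphi\rangle\dd\mu=\int\langle g,\varphi\rangle\dd x$ for all $\varphi\in W^{s,2}(\R^n;\R^k)$ compactly supported in $B_1$. Then
\[
E(w;B_\theta)\le\theta^\beta E(w;B_1)+c_*\av g{B_1}.
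\]
\end{lemma}

\begin{proof}
Fix $\gamma\in(\beta,\min\{2s,1\})$. The number $\theta$ will be chosen at the end, and the constants $c$ below do not depend on it. Suppose that the claim fails for $\eps_0=1/j$ and $c_*=j$, for every $j\in\mathbb N$. After a normalization we obtain $b_j,\bar b_j,w_j,g_j$ with
\[
(w_j)_{B_1}=0,\qquad E(w_j;B_1)\le1,\qquad\av{g_j}{B_1}\le1/j,\qquad E(w_j;B_\theta)>\theta^\beta.
\]
Test with $\eta^2w_j$, where $\eta\in C_0^\infty(B_{3/4})$ equals one on $B_{1/2}$. On $B_1\times B_1$ we use \eqref{point} with $q=2$. The rest of the double integral is bounded by
\[
c\int_{B_{3/4}}|w_j|\big(|w_j|+\Tail(w_j;B_1)\big)\dd x\le c.
\]
Hence $[w_j]_{s,2;B_{1/2}}\le c$. Along a subsequence, $w_j\to w$ weakly in $W^{s,2}(B_{1/2})$ and strongly in $L^2(B_{1/2})$, and $b_j$ converges a.e.\ in $B_1\times B_1$ to a constant admissible matrix $\bar b$.

For $\varphi\in C_0^\infty(B_{1/4};\R^k)$ we have
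\[
\int_{B_{1/2}}\int_{B_{1/2}}\langle b_j\delta w_j,\delta\varphi\rangle\dd\mu=\int\langle g_j+F_j,\varphi\rangle\dd x,\qquad
F_j(x):=-2\int_{\R^n\setminus B_{1/2}}\frac{b_j\,\delta w_j\dd y}{|x-y|^{n+2s}},
\]
and $|F_j|\le c(1+|w_j|)$ in $B_{1/4}$. By dominated convergence $b_j^T\delta\varphi\to\bar b^T\delta\varphi$ in $L^2(B_{1/2}\times B_{1/2};\mu)$, so we may pass to the limit. We extend $w$ by zero outside $B_{1/2}$, which adds to the right-hand side a term bounded by $c|w|$, and we multiply by $\bar b^{-1}$. The result is $(-\Delta)^sw=F$ in $B_{1/4}$, with $|F|\le c(1+|w|)$. By Lemma \ref{flap}, $\|w\|_{C^{0,\gamma}(B_{1/8})}\le c$.

The part of $\Tail(w_j-(w_j)_{B_\theta};B_\theta)$ coming from $\R^n\setminus B_{1/8}$ is at most $c\theta^{2s}(1+|(w_j)_{B_\theta}|)$. In all the other terms of the excess we use the strong convergence. Since $\gamma<2s$, we get
\[
\theta^\beta\le\limsup_{j\to\infty}E(w_j;B_\theta)\le c\theta^\gamma+c\theta^{2s}\int_\theta^{1/8}r^{\gamma-2s-1}\dd r+c\theta^{2s}\le c\theta^\gamma.
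\]
This is a contradiction if $\theta$ is chosen so that $c\theta^{\gamma-\beta}<1$.
\end{proof}

\begin{proposition}[Regularity criterion]\label{crit}
Let $x_0\in\Omega$ and $0<\alpha<\min\{2s,1\}$. If $r^{1-s}\av{Du}{B_r(x_0)}\to0$ as $r\to0$, then $Du$ is of class $C^{0,\alpha}$ near $x_0$.
\end{proposition}

\begin{proof}
Assume \eqref{norm} and let $v,a,f$ be as in Proposition \ref{diff}. Fix $\beta\in(\alpha,\min\{2s,1\})$ and take $\theta,\eps_0$ from Lemma \ref{decay}. For $x\in B_1$ and $r\le1/4$ put
\[
E(x,r):=E(v;B_r(x)),\qquad S(x,r):=1+|(u)_{B_r(x)}|+|(v)_{B_r(x)}|.
\]

\emph{Step 1: One scale.} Let $\omega_0(t):=\sup_{|w|\le t}|\partial A(w)-\partial A(0)|$. Then $|a-\partial A(0)|\le\omega_0(t)+2\Lambda|U|/t$ for every $t>0$. By Poincar\'e's inequality,
\[
\fint_{B_r(x)}\fint_{B_r(x)}|U|\le cr^{-s}\fint_{B_r(x)}|u-(u)_{B_r(x)}|\le cr^{1-s}\big(E(x,r)+S(x,r)\big).
\]
Choose $t$ with $\omega_0(t)\le\eps_0/2$. We find $\eps_1>0$ such that
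\begin{equation}\label{small}
r^{1-s}\big(E(x,r)+S(x,r)\big)\le\eps_1
\end{equation}
forces the average of $|a-\partial A(0)|$ over $B_r(x)\times B_r(x)$ to be at most $\eps_0$. On this set $\chi=1$. Lemma \ref{decay} therefore applies to $v(x+r\,\cdot)$, with $b$ the rescaling of $\chi a$, $\bar b=\partial A(0)$ and $g=r^{2s}f(x+r\,\cdot)$. Using \eqref{af} and Poincar\'e's inequality, we obtain that \eqref{small} implies
\begin{equation}\label{step}
\begin{cases}
\,E(x,\theta r)\le\theta^\beta E(x,r)+c_1r^{2s}\big(E(x,r)+S(x,r)\big),\\
\,S(x,\theta r)\le S(x,r)+c_1E(x,r)+c_1rS(x,r),
\end{cases}
\end{equation}
with $c_1$ independent of $x$ and $r$. The second line is the usual comparison of averages.

\emph{Step 2: All scales.} Let $L:=1+2c_1/(1-\theta^\alpha)$ and $Z:=E(x,r)+S(x,r)$. Suppose that
\begin{equation}\label{start}
rL\le1,\qquad c_1r^{2s}(L+1)\le\theta^\alpha-\theta^\beta,\qquad r^{1-s}(L+1)Z<\eps_1.
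\end{equation}
We claim that
\begin{equation}\label{ind}
E(x,\theta^jr)\le\theta^{j\alpha}Z,\qquad S(x,\theta^jr)\le LZ\qquad\text{for all }j\ge0.
\end{equation}
This is clear for $j=0$. If it holds up to the index $j$, then \eqref{small} holds at the radii $r,\dots,\theta^jr$. By \eqref{step} and $\alpha<2s$,
\begin{align*}
E(x,\theta^{j+1}r)&\le\theta^{\beta+j\alpha}Z+c_1r^{2s}\theta^{2sj}(L+1)Z\le\theta^{(j+1)\alpha}Z,\\
S(x,\theta^{j+1}r)&\le Z+c_1\sum_{i\le j}\big(\theta^{i\alpha}+\theta^irL\big)Z\le LZ,
\end{align*}
and the claim follows.

\emph{Step 3: The initial scale.} The function $e(\varrho):=\varrho^{1-s}\av v{B_\varrho}$ tends to zero as $\varrho\to0$. It is bounded on $(0,\infty)$, because $v\in L^2(\R^n)$ and $n\ge2$. Splitting the tail into annuli, we get
\[
r^{1-s}\big(E(0,r)+|(v)_{B_r}|\big)\le c\sum_{j\ge0}2^{-j(1+s)}e(2^jr)\longrightarrow0\qquad\text{as }r\to0.
\]
Also $|(u)_{B_\varrho}-(u)_{B_{2\varrho}}|\le c\varrho^se(2\varrho)$ for $\varrho\le1$, so $(u)_{B_r}$ stays bounded. Hence \eqref{start} holds for $x=0$ and some $r\le1/4$. For this $r$, the quantity $Z$ is continuous in $x$, by the continuity of translations in $L^2$. Thus \eqref{start} and \eqref{ind} hold for all $x$ near $0$. For such $x$ and all $\varrho\le r$ we obtain $\av{v-(v)_{B_\varrho(x)}}{B_\varrho(x)}\le c\varrho^\alpha$. Campanato's theorem \cite[Chapter 2]{Giu} concludes the proof.
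\end{proof}

\section{Systems of small order}\label{s5}

Let $\G_t(z):=(4\pi t)^{-n/2}e^{-|z|^2/(4t)}$ and $P_tw:=\G_t*w$. By scaling, for every $t>0$,
\begin{equation}\label{sub}
|z|^{-n-2s}=c_{n,s}\,t^{-s}\int_0^\infty\G_{\sigma t}(z)\dd\nu(\sigma),\qquad\dd\nu(\sigma):=s\sigma^{-1-s}\dd\sigma.
\end{equation}
Note that $\nu((1,\infty))=1$.

\subsection{Linear systems with measurable coefficients}
In this subsection $a$ is any admissible field, and $V\in W^{s,2}(\R^n;\R^k)$, $V\not\equiv0$, and $F\in L^2(\R^n;\R^k)$ satisfy
\begin{equation}\label{glob}
\iint\langle a\,\delta V,\delta\varphi\rangle\dd\mu=\int\langle F,\varphi\rangle\dd x\qquad\text{for all }\varphi\in W^{s,2}(\R^n;\R^k).
\end{equation}
For $1<p<\infty$ we define
\[
M(t):=\big\|P_t|V|^2\big\|_{L^p(\R^n)},\qquad M_F(t):=\big\|P_t|F|^2\big\|_{L^p(\R^n)}.
\]
The function $M$ is positive, non-increasing and $C^1$ on $(0,\infty)$.

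\begin{lemma}[Heat semigroup inequality]\label{heat}
Fix $t>0$ and set
\[
\phi(\sigma):=\frac{M(t+\sigma t)}{M(t)}\in[0,1],\qquad\Gamma:=-\frac{tM'(t)}{M(t)}.
\]
Then
\begin{equation}\label{key}
\int_0^\infty(1-\phi)\dd\nu\le4\Lambda^4\int_0^\infty\min\{(p-1)\Gamma\sigma,\phi(\sigma)\}\dd\nu(\sigma)+ct^s\Big(\frac{M_F(t)}{M(t)}\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\rho:=|V|^2$, $g:=P_t\rho$ and $W:=P_t(g^{p-1})$, and abbreviate $M=M(t)$. The weight $W$ is positive, bounded and Lipschitz, so $WV$ is a test function in \eqref{glob}. We shall use the function
\[
H(X,Y):=\frac{(X-Y)_+^2}X,\qquad X,Y>0,
\]
which is jointly convex and satisfies $H(X,Y)\le X$.

\emph{Step 1: A pointwise inequality.} Suppose that $d:=W(x)-W(y)\ge0$, and write $\xi:=\delta V$. Then $\delta(WV)=W(x)\xi+d\,V(y)$ and $\delta\rho=|\xi|^2+2\langle\xi,V(y)\rangle$. Since $d\le W(x)$,
\begin{align*}
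2\Lambda\langle a\xi,\delta(WV)\rangle-\delta W\,\delta\rho
&\ge W(x)|\xi|^2-(2\Lambda^2+2)\,d\,|\xi||V(y)|\\
&\ge-4\Lambda^4\frac{d^2}{W(x)}\rho(y).
\end{align*}
By symmetry, for all $x,y$,
\[
\delta W\,\delta\rho\le2\Lambda\langle a\,\delta V,\delta(WV)\rangle+4\Lambda^4\big[\rho(y)H(W(x),W(y))+\rho(x)H(W(y),W(x))\big].
\]
The left-hand side is $\mu$-integrable, because $|\delta\rho|\le(|V(x)|+|V(y)|)|\delta V|$ and $W$ is bounded and Lipschitz. We integrate with respect to $\mu$ and use \eqref{glob} and \eqref{sub}. This gives
\begin{equation}\label{I-II}
\int_0^\infty\mathrm I(\sigma)\dd\nu\le4\Lambda^4\int_0^\infty\mathrm{II}(\sigma)\dd\nu+ct^s\int|F||V|W\dd x,
\end{equation}
where
\begin{align*}
\mathrm I(\sigma)&:=\iint\delta W\,\delta\rho\ \G_{\sigma t}(x-y)\dd x\dd y,\\
\mathrm{II}(\sigma)&:=2\iint\rho(y)H(W(y+z),W(y))\,\G_{\sigma t}(z)\dd y\dd z.
\end{align*}

\emph{Step 2: The first and the last term.} By H\"older's inequality,
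\begin{equation}\label{hol}
\int g^{p-1}P_{\sigma t}g\dd x\le M^{p-1}M(t+\sigma t)=M^p\phi(\sigma).
\end{equation}
As $P_t$ is symmetric, it follows that
\begin{equation}\label{Ib}
\mathrm I(\sigma)=2\int W(\rho-P_{\sigma t}\rho)\dd x=2\int g^{p-1}(g-P_{\sigma t}g)\dd x\ge2M^p(1-\phi(\sigma)).
\end{equation}
In the same way $\int\rho W\dd x=M^p$ and $\int|F|^2W\dd x\le M^{p-1}M_F(t)$, so that
\begin{equation}\label{Fb}
\int|F||V|W\dd x\le M^p\big(M_F(t)/M\big)^{1/2}.
\end{equation}

\emph{Step 3: The term $\mathrm{II}$.} For fixed $z$, Jensen's inequality gives
\[
H(W(\cdot+z),W)\le P_t\big[H(g^{p-1}(\cdot+z),g^{p-1})\big].
\]
Moving $P_t$ onto $\rho$, we obtain
\begin{equation}\label{IIa}
\mathrm{II}(\sigma)\le2\iint g(y)H\big(g(x)^{p-1},g(y)^{p-1}\big)\G_{\sigma t}(x-y)\dd x\dd y.
\end{equation}
From $H(X,Y)\le X$ and \eqref{hol} we get a first bound,
\begin{equation}\label{IIb}
\mathrm{II}(\sigma)\le2M^p\phi(\sigma).
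\end{equation}
For the second bound, note that the integrand in \eqref{IIa} vanishes unless $r:=g(y)/g(x)<1$. In that case $g(y)H(g(x)^{p-1},g(y)^{p-1})=g(x)^pr(1-r^{p-1})^2$, and
\[
\frac{r^{1/2}(1-r^{p-1})}{p-1}\le\int_r^1\lambda^{p-3/2}\dd\lambda\le\int_r^1\lambda^{p/2-1}\dd\lambda=\frac2p(1-r^{p/2}).
\]
Let $\psi:=g^{p/2}$. By symmetry, Plancherel's theorem and the inequality $1-e^{-\lambda}\le\lambda$,
\[
\mathrm{II}(\sigma)\le\frac{4(p-1)^2}{p^2}\iint|\delta\psi|^2\G_{\sigma t}(x-y)\dd x\dd y\le\frac{8(p-1)^2}{p^2}\,\sigma t\int|D\psi|^2\dd x.
\]
On the other hand,
\[
pM^{p-1}M'(t)=p\int g^{p-1}\Delta g\dd x=-\frac{4(p-1)}p\int|D\psi|^2\dd x.
\]
The integration by parts is justified because $g$ is bounded, while $Dg$, $\Delta g$ and $|Dg|^2/g\le(|D\G_t|^2/\G_t)*\rho$ are integrable. The last two displays give
\begin{equation}\label{IIc}
\mathrm{II}(\sigma)\le2(p-1)\Gamma\sigma M^p.
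\end{equation}
We insert \eqref{Ib}, \eqref{Fb}, \eqref{IIb} and \eqref{IIc} in \eqref{I-II} and divide by $2M^p$. This is \eqref{key}.
\end{proof}

To exploit \eqref{key} we need a time at which $M$ behaves like a power. We select it as a maximum point, in the spirit of P\'olya peaks.

\begin{proposition}[Improvement of the blow-up rate]\label{rate}
Let $s\le1/(64\Lambda^4)$ and $1<p\le\kappa_2$. If $M(t)+M_F(t)\le c_0t^{-1/4-s}$ on $(0,1]$, then $t^{1/4}M(t)$ is bounded on $(0,1]$.
\end{proposition}

\begin{proof}
Put $\lambda:=1/(4\Lambda^4)$, so that $\lambda\le1/4$, $s\le\lambda/16$ and $\kappa_2^s=e^{\lambda/2}$. Define $t_1\in(0,1)$ by $(1+1/\lambda)t_1^{1/4}=1/96$. For $\eps>0$ let
\[
\vartheta(t):=t^{1/2}(t+\eps)^{-1/4}.
\]
Then $\vartheta(t)\le t^{1/4}$ and $1/4\le t\vartheta'/\vartheta\le1/2$. Since $s<1/4$, the product $\vartheta M$ tends to zero as $t\to0$. It therefore attains its maximum over $(0,1]$ at some point $t_0$. It suffices to bound this maximum independently of $\eps$, and then to let $\eps\to0$.

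If $t_0\ge t_1$, the maximum is at most $M(t_1)$. Suppose that $t_0<t_1$, and apply Lemma \ref{heat} with $t=t_0$. As $t_0$ is an interior maximum point, $\Gamma=t_0\vartheta'(t_0)/\vartheta(t_0)\le1/2$. Moreover $M(t)\le(t/t_0)^{-1/4}M(t_0)$ for $t_0\le t\le1$, and $M(t)\le M(1)$ for $t\ge1$. Hence $\phi(\sigma)\le\sigma^{-1/4}+t_0^{1/4}$, and
\[
Q:=\int_1^\infty\phi\dd\nu\le4s+t_0^{1/4}\le\frac\lambda4+t_1^{1/4}.
\]
On $(0,1)$ we use $(p-1)\Gamma\le\kappa_2$, $\phi\le1$, $e^{\lambda/2}\le1+9\lambda/16$ and $s\le1/64$. These give
\begin{align*}
\int_0^1\min\{(p-1)\Gamma\sigma,\phi\}\dd\nu&\le\int_0^1\min\{\kappa_2\sigma,1\}\dd\nu=\frac{\kappa_2^s-1+s}{1-s}\\
&\le\frac{64}{63}\Big(\frac9{16}+\frac1{16}\Big)\lambda\le\frac{2\lambda}3.
\end{align*}
The left-hand side of \eqref{key} is at least $1-Q$. Therefore
\[
ct_0^s\Big(\frac{M_F(t_0)}{M(t_0)}\Big)^{1/2}\ge1-\frac23-\Big(1+\frac1\lambda\Big)Q\ge\frac13-\frac5{16}-\frac1{96}=\frac1{96}.
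\]
It follows that $M(t_0)\le ct_0^{2s}M_F(t_0)\le cc_0t_0^{s-1/4}$, and so $\vartheta(t_0)M(t_0)\le cc_0$.
\end{proof}

\subsection{Application to the gradient}

\begin{proposition}\label{grad}
Let $s\le1/(64\Lambda^4)$ and let $u$ be a weak solution to \eqref{sys}. For $1\le p\le\kappa_2$,
\begin{equation}\label{Hp}
\sup_{0<t\le1}t^{1/4}\big\|P_t(\one_K|Du|^2)\big\|_{L^p(\R^n)}<\infty\qquad\text{for every compact }K\subset\Omega.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Cut-off.} Assume \eqref{norm} and let $v,a,f$ be as in Proposition \ref{diff}. Take $\eta\in C_0^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ on $B_1$, and set $V:=\eta v$. We may assume that $V\not\equiv0$, since otherwise $Du=0$ near the origin. For $\varphi\in W^{s,2}(\R^n;\R^{N\times n})$ we have the identity
\[
\langle a\,\delta V,\delta\varphi\rangle-\langle a\,\delta v,\delta(\eta\varphi)\rangle=\delta\eta\,\big[\langle a\,v(y),\varphi(x)\rangle-\langle a\,v(x),\varphi(y)\rangle\big].
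\]
Since $s<1/2$, the kernel $\mathcal K(z):=\min\{|z|,1\}|z|^{-n-2s}$ is integrable. We integrate the identity with respect to $\mu_\chi$, use \eqref{lin} with the test function $\eta\varphi$, and add the part of $\mu$ that was cut off. We find that $V$ solves \eqref{glob} with
\[
F(x):=\eta f+2\int_{\R^n}\frac{\chi(x-y)\,\delta\eta\ a\,v(y)+(1-\chi(x-y))\,a\,\delta V}{|x-y|^{n+2s}}\dd y.
\]
In particular $|F|\le\eta|f|+c|v|+c\,\mathcal K*|v|$. By \cite[Lemma 7.16]{GT}, for a.e.\ $x\in B_2$,
\[
|u(x)-(u)_{B_2}|\le c\int_{B_2}\frac{|Du(y)|}{|x-y|^{n-1}}\dd y\le c\,(\mathcal K*|v|)(x).
\]
Thus \eqref{af} and the Cauchy--Schwarz inequality give $|F|^2\le c(\one_{B_2}+|v|^2+\mathcal K*|v|^2)$. Since $P_t$ commutes with convolutions, for every exponent $p$ we have
\begin{equation}\label{MF}
M(t)+M_F(t)\le c+c\big\|P_t|v|^2\big\|_{L^p(\R^n)}.
\end{equation}

\emph{Step 2: Bootstrap in $p$.} Property \eqref{Hp} is local and scale invariant, and it holds for $p=1$. Suppose that it holds for an exponent $p_0$, and let $p_0<p\le\kappa_2$ satisfy $\frac n2(1/p_0-1/p)\le s$. By Young's convolution inequality, for $t\le1$,
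\[
\big\|P_t|v|^2\big\|_{L^p}\le ct^{-s}\big\|P_{t/2}|v|^2\big\|_{L^{p_0}}\le ct^{-1/4-s}.
\]
By \eqref{MF}, Proposition \ref{rate} applies and gives $M(t)\le ct^{-1/4}$. As $V=Du$ in $B_1$, this proves \eqref{Hp} for $p$. Every $p\le\kappa_2$ is reached in finitely many steps.
\end{proof}

\section{Partial regularity and proof of the theorems}\label{s6}

\subsection{Proof of Theorem \ref{t2}}
The differentiability statements are in Proposition \ref{diff}. By Proposition \ref{crit}, the set on the right of \eqref{char} is contained in $\Omega_u$. The opposite inclusion holds because $Du$ is bounded near regular points. \qed

\subsection{Proof of Theorem \ref{t1} and of Corollary \ref{cor}}
The first line of \eqref{main} follows from \eqref{char} and Proposition \ref{crit}. For the other two we assume \eqref{norm} and estimate $\Sigma:=B_1\setminus\Omega_u$.

\emph{Step 1: Codimension $\kappa_1$.} We argue as in \cite{Min,DMN2}. Let $2\le q<q_*$ and $s<\beta<s+(1-s)q/2$, and put $w:=|Du|^{q/2}$. By \eqref{qstar},
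\[
\mathfrak m(X):=\int_X\int_{B_4}\frac{|\delta w|^2}{|x-y|^{n+2s}}\dd y\dd x
\]
is a finite measure on $B_4$. Let $\Sigma_\beta$ be the set of $x\in B_1$ such that
\[
\limsup_{r\to0}r^{2\beta-n}\mathfrak m(B_r(x))=\infty.
\]
It is empty if $2\beta\ge n$. Otherwise $\mathcal H^{n-2\beta}(\Sigma_\beta)=0$, by Vitali's covering lemma. If $x\in B_1\setminus\Sigma_\beta$, the fractional Poincar\'e inequality gives
\[
\av{w-(w)_{B_r(x)}}{B_r(x)}\le cr^{s-n/2}\mathfrak m(B_r(x))^{1/2}\le c(x)r^{s-\beta}\qquad\text{for }r\le1.
\]
Since $\beta>s$, a dyadic summation yields $\av w{B_r(x)}\le c(x)r^{s-\beta}$. Hence
\[
\av{Du}{B_r(x)}\le\av w{B_r(x)}^{2/q}\le c(x)r^{-2(\beta-s)/q}=o(r^{s-1}).
\]
By \eqref{char}, $\Sigma\subset\Sigma_\beta$. The number $2\beta$ can be taken arbitrarily close to $2s+(1-s)q_*=\kappa_1$. So $\dimH\Sigma\le n-\kappa_1$ if $n\ge\kappa_1$, and $\Sigma=\emptyset$ if $n<\kappa_1$.

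\emph{Step 2: Codimension $\kappa_2$.} Let $s\le1/(64\Lambda^4)$, $p:=\kappa_2$, $v:=\one_{B_4}Du$ and $r_j:=2^{-j}$. Define
\[
S_j:=\Big\{x\in B_1\colon\fint_{B_{r_j}(x)}|v|^2\dd y\ge r_j^{-3/2}\Big\}.
\]
Since $1-s>3/4$, it follows from \eqref{char} that every point of $\Sigma$ belongs to infinitely many of the sets $S_j$. If $x\in S_j$, then $P_{r_j^2}|v|^2\ge r_j^{-3/2}/c$ in $B_{r_j}(x)$. Take a maximal disjoint family of balls of radius $r_j$ centred in $S_j$, and let $L_j$ be its cardinality. By Proposition \ref{grad},
\[
L_jr_j^{n-3p/2}\le c\big\|P_{r_j^2}|v|^2\big\|_{L^p}^p\le cr_j^{-p/2},\qquad\text{that is,}\qquad L_j\le cr_j^{p-n}.
\]
The doubled balls cover $S_j$. If $n<p$, then $S_j$ is empty for large $j$, and $\Sigma=\emptyset$. If $n\ge p$, then $\sum_jL_jr_j^d<\infty$ for every $d>n-p$, and so $\mathcal H^d(\Sigma)=0$. This completes the proof of Theorem \ref{t1}.

Finally, the hypothesis of Corollary \ref{cor} says that $s<1/(64\Lambda^4)$ and $n<\kappa_2$. \qed

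\subsection{Proof of Theorem \ref{t3}}
Take an odd function $b\in C^1(\R)$, supported in $\{1/2\le|t|\le2\}$, with $|b'|\le1$ and
\[
b(1+t)=\frac t{\log(1/|t|)}\qquad\text{for small }t\ne0.
\]
The field $A(w):=(w_1,w_2+b(w_1))$ satisfies \eqref{ass} with $\Lambda=2$, and $\partial A$ is uniformly continuous.

Let $X:=B_1(Re_1)$, with $R$ large. Let $u_1$ be the $s$-harmonic function in $B_1$ whose exterior datum is $-|y|^s$ on $X$, $|y|^s$ on $-X$, and zero elsewhere. By the Poisson formula for the ball \cite{FR}, $u_1$ is odd, smooth in $B_1$, and
\[
\|u_1\|_{L^\infty(B_1)}+\|Du_1\|_{L^\infty(B_{3/4})}\le cR^{-n-s}.
\]
For large $R$ we thus have $|\delta u_1|\le|x-y|^s/2$ whenever $x\in\Omega=B_{1/2}$ and $y\notin X\cup(-X)$. Consequently, in
\[
F(x):=\int_{\R^n}b\Big(\frac{u_1(x)-u_1(y)}{|x-y|^s}\Big)\frac{\dd y}{|x-y|^{n+s}},\qquad x\in\Omega,
\]
only $y\in X\cup(-X)$ contributes, and $F$ is Lipschitz in $\Omega$. Let $u_2$ be the multiple of $I_{2s}(\one_\Omega F)$ for which $\iint\delta u_2\,\delta\varphi\dd\mu=-2\int_\Omega F\varphi\dd x$ for all test functions $\varphi$. Then $u:=(u_1,u_2)$ is a bounded weak solution to \eqref{sys} in $\Omega$. Since $F$ is Lipschitz, $Du_2$ is H\"older continuous near the origin, and $0\in\Omega_u$.

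Uniformly for $y\in X$, as $t\to0$,
\[
\frac{u_1(te_1)-u_1(\pm y)}{|te_1\mp y|^s}=\pm1+t\zeta(y)+O(t^2),\qquad\zeta(y):=\frac{D_1u_1(0)}{|y|^s}+\frac{sy_1}{|y|^2}.
\]
For large $R$ we have $\zeta\ge s/(2R)$ on $X$. Moreover $b(-1+t)=b(1+t)$ for small $t$. Hence $F(0)=0$ and
\begin{equation}\label{log}
\lim_{t\downarrow0}\frac{\log(1/t)}tF(te_1)=2\int_X\frac{\zeta(y)}{|y|^{n+s}}\dd y>0.
\end{equation}
Suppose that $u_2$ is $C^{1,\alpha}$ near $0$ for some $\alpha\in(2s,1)$. The operator $(-\Delta)^s$ maps compactly supported $C^{1,\alpha}$ functions to $C^{1,\alpha-2s}$ functions \cite[Proposition 2.6]{Si}. After a cut-off, it follows that $F$ is $C^{1,\alpha-2s}$ near $0$. By \eqref{log}, $D_1F(0)=0$, and so $|F(te_1)|\le ct^{1+\alpha-2s}$. This contradicts \eqref{log}. \qed

\begin{thebibliography}{99}

\bibitem{AB} C.~A. Antonini, P. Baroni, \emph{Partial regularity for vectorial local-nonlocal problems}, arXiv:2607.15795.

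\bibitem{BDNS} L. Behn, L. Diening, S. Nowak, T. Scharle, \emph{The De Giorgi method for local and nonlocal systems}, arXiv:2404.04063.

\bibitem{BE} T. B\"ohnlein, M. Egert, \emph{Explicit improvements for $L^p$-estimates related to elliptic systems}, arXiv:2302.09039.

\bibitem{BL} L. Brasco, E. Lindgren, \emph{Higher Sobolev regularity for the fractional $p$-Laplace equation in the superquadratic case}, Adv. Math. 304 (2017).

\bibitem{CCV} L. Caffarelli, C.~H. Chan, A. Vasseur, \emph{Regularity theory for parabolic nonlinear integral operators}, J. Amer. Math. Soc. 24 (2011).

\bibitem{CD} A. Carbonaro, O. Dragi\v cevi\'c, \emph{Convexity of power functions and bilinear embedding for divergence-form operators with complex coefficients}, J. Eur. Math. Soc. 22 (2020).

\bibitem{CM} A. Cialdea, V. Maz'ya, \emph{Criterion for the $L^p$-dissipativity of second order differential operators with complex coefficients}, J. Math. Pures Appl. 84 (2005).

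\bibitem{DMN1} C. De Filippis, G. Mingione, S. Nowak, \emph{Partial regularity in nonlocal systems I}, arXiv:2501.08405.

\bibitem{DMN2} C. De Filippis, G. Mingione, S. Nowak, \emph{Partial regularity in nonlocal systems II}, arXiv:2602.18848.

\bibitem{DKLN} L. Diening, K. Kim, H.-S. Lee, S. Nowak, \emph{Nonlinear nonlocal potential theory at the gradient level}, arXiv:2402.04809.

\bibitem{DPV} E. Di Nezza, G. Palatucci, E. Valdinoci, \emph{Hitchhiker's guide to the fractional Sobolev spaces}, Bull. Sci. Math. 136 (2012).

\bibitem{FR} X. Fern\'andez-Real, X. Ros-Oton, \emph{Integro-Differential Elliptic Equations}, Birkh\"auser, 2024.

\bibitem{GT} D. Gilbarg, N.~S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{Giu} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{GM} E. Giusti, M. Miranda, \emph{Sulla regolarit\`a delle soluzioni deboli di una classe di sistemi ellittici quasi-lineari}, Arch. Ration. Mech. Anal. 31 (1968).

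\bibitem{Ko} A. Koshelev, \emph{Regularity Problem for Quasilinear Elliptic and Parabolic Systems}, Lecture Notes in Math. 1614, Springer, 1995.

\bibitem{KMS} T. Kuusi, G. Mingione, Y. Sire, \emph{Nonlocal self-improving properties}, Anal. PDE 8 (2015).

\bibitem{KMS1} T. Kuusi, G. Mingione, Y. Sire, \emph{Nonlocal equations with measure data}, Comm. Math. Phys. 337 (2015).

\bibitem{Min} G. Mingione, \emph{The singular set of solutions to non-differentiable elliptic systems}, Arch. Ration. Mech. Anal. 166 (2003).

\bibitem{MS} C. Mooney, O. Savin, \emph{Some singular minimizers in low dimensions in the calculus of variations}, Arch. Ration. Mech. Anal. 221 (2016).

\bibitem{Si} L. Silvestre, \emph{Regularity of the obstacle problem for a fractional power of the Laplace operator}, Comm. Pure Appl. Math. 60 (2007).

\end{thebibliography}

\end{document}
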